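# Gabor Phase Retrieval with a Random Window at Optimal Rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the recovery of a signal in $\mathbb C^n$ from samples of its spectrogram, a problem known as *Gabor phase retrieval*. It arises in ptychography and audio processing, where all measurement vectors are time-frequency shifts of one window. We show that for a window with i.i.d. complex Gaussian entries, $Cn$ randomly placed samples determine all signals simultaneously. A semidefinite program recovers them with a dimension-free error bound, even if a constant fraction of the samples is arbitrarily corrupted. Both the number of samples and the error bound are optimal up to absolute constants.

## 1 Introduction

Many imaging devices record only intensities, so that the phases of the linear measurements are lost. When the measurement vectors are independent and Gaussian, it is well understood how many intensities are needed and how to invert them. Physical devices offer much less freedom. Often one can choose a single probe, and every measurement is taken with a shifted or modulated copy of it. This paper shows that such a device can match the Gaussian model up to constants.

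### 1.1 Phase Retrieval via Convex Optimization

In phase retrieval one observes $y_j=|a_j^*x|^2+e_j$ for $j=1,\dots,m$, where $e$ is noise. With $\mathcal A(X)=(a_j^*Xa_j)_{j=1}^m$ this reads $y=\mathcal A(xx^*)+e$. The PhaseLift approach [CSV13] drops the rank constraint. We use the version
$$
\min\ \|\mathcal A(X)-y\|_{\ell_1}\quad\text{s.t.}\quad X\succeq0. \tag{1.1}
$$
For independent Gaussian $a_j$, Candès and Li [CL14] proved that $m\gtrsim n$ measurements suffice to recover all signals with error $O(\|e\|_{\ell_1}/m)$. Hand [Han17] added robustness to a constant fraction of outliers.

Guarantees for structured vectors are typically weaker. Sampling from a projective 4-design works with $O(n\log n)$ measurements [KRT17], but an exact 4-design has at least of order $n^4$ elements. For 2-designs, order $n^2$ measurements may be necessary [GKK15]. For coded diffraction patterns [CLS15], Huang and Li [HL26] recently showed that $O(\log n)$ independent masks recover a fixed signal.

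### 1.2 Phase Retrieval from Gabor Measurements

In the Gabor model, the $a_j$ are taken from the $n^2$ vectors
$$
g_{(t,k)}(u)=e^{2\pi i ku/n}g(u-t),\qquad (t,k)\in\mathbb Z_n^2,
$$
generated by one window $g\in\mathbb C^n$.

Bojarovska and Flinth [BF16] showed that all $n^2$ intensities determine every signal if the ambiguity function of $g$ has no zeros. Stability estimates were studied in [AW21]; see also [Li26] for explicit windows with quantitative bounds. Guarantees with fewer samples are available for nonvanishing or generic signals [JEH16, BCE23]. Pfander and Salanevich [PS19] obtained a robust algorithm with $O(n\log n)$ measurements by adding auxiliary windows designed for polarization. Salanevich [Sal23] constructed small injective multi-window Gabor frames.

These works leave open whether a *single* window and a linear number of samples allow *stable* recovery of *all* signals. We are not aware of a dimension-free stability bound with $o(n^2)$ samples, even without regard to efficiency. We answer the question affirmatively. For cyclic groups and rank one, our main result, Theorem 2.1, gives the following.

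**Theorem 1.1.** *There is an absolute constant $C$ with the following property. Let $g\sim\mathcal{CN}(0,\mathrm{Id}_n)$. Independently of $g$, draw $\lambda_1,\dots,\lambda_m$ independently and uniformly from $\mathbb Z_n^2$, and set $a_j=g_{\lambda_j}$. If $m\ge Cn$, then with probability at least $1-C/n$, for all $x\in\mathbb C^n$ and all $e\in\mathbb R^m$, every minimizer $\hat X$ of (1.1) satisfies*
$$
\|\hat X-xx^*\|_*\le C\,\frac{\|e\|_{\ell_1}}m .
$$

Our starting point is the idea by which Jung, Krahmer and Stöger [JKS17] obtained linear scaling in the number of sources for blind demixing. Instead of estimating pairwise incoherences, they write a whole superposition as a matrix applied to one Gaussian vector. They then control all such matrices at once, using the chaos bound of [KMR14] and covering estimates of Maurey type. We apply this idea to averages of time-frequency shifts and combine it with an uncertainty principle for the ambiguity function of $g$.

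## 2 General Framework and Main Result

### 2.1 Notation

We write $\|\cdot\|$ for the Euclidean and the operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|_*$ for the nuclear norm. The restriction of a vector $e$ to an index set $J$ is $e_J$. Logarithms are natural. The letters $C,c$ denote positive absolute constants, and $a\lesssim b$ means $a\le Cb$. Subscripts indicate dependence on parameters. Finally, $\mathcal H_r$ is the set of Hermitian $n\times n$ matrices with at most $r$ negative eigenvalues.

### 2.2 The General Model

Let $G$ be any finite abelian group of order $n\ge2$. This includes images, $G=\mathbb Z_d^2$, and qubit systems, $G=\mathbb Z_2^d$. Identify $\mathbb C^G$ with $\mathbb C^n$ and set $\Gamma=G\times\widehat G$. For $\lambda=(t,\chi)\in\Gamma$ define the unitary matrix $\pi(\lambda)$ by
$$
(\pi(\lambda)x)(u)=\chi(u)x(u-t).
$$
Then $\pi(\lambda)^*$ is a scalar multiple of $\pi(-\lambda)$, and
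$$
\operatorname{Tr}\big(\pi(\lambda)^*\pi(\mu)\big)=n\,\mathbf 1_{\lambda=\mu},\qquad
\pi(\lambda)^*\pi(\mu)\pi(\lambda)=[\lambda,\mu]\,\pi(\mu), \tag{2.1}
$$
where $[(t,\chi),(t',\chi')]=\chi'(t)\overline{\chi(t')}$.

Throughout, $g\sim\mathcal{CN}(0,\mathrm{Id}_n)$ and $g_\lambda=\pi(\lambda)g$. The points $\lambda_1,\dots,\lambda_m$ are i.i.d. uniform on $\Gamma$ and independent of $g$. We set
$$
f_H(\lambda)=g_\lambda^*Hg_\lambda,\qquad \mathcal A(H)=\big(f_H(\lambda_j)\big)_{j=1}^m .
$$

For functions on $\Gamma$, the norms $\|\cdot\|_{L_p}$ refer to the uniform probability measure. The characters $[\,\cdot\,,\mu]$ form an orthonormal basis of $L_2$. We write $\hat f(\mu)$ for the coefficients of $f$ in this basis, so that $\|f\|_{L_2}=\|\hat f\|$.

For a matrix $H$ let $w_H(\mu)=n^{-1/2}\operatorname{Tr}(\pi(\mu)^*H)$. By (2.1) we have $H=n^{-1/2}\sum_\mu w_H(\mu)\pi(\mu)$, and
$$
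\|w_H\|=\|H\|_F,\qquad |w_H(\mu)|\le n^{-1/2}\|H\|_* . \tag{2.2}
$$
The normalized *ambiguity function* of the window is $\alpha(\mu)=n^{-1/2}g^*\pi(\mu)g$. The second identity in (2.1) gives
$$
\widehat{f_H}(\mu)=w_H(\mu)\,\alpha(\mu). \tag{2.3}
$$
For $\mu=0$ this says that the full Gabor system is a tight frame:
$$
\frac1{n^2}\sum_{\lambda\in\Gamma}f_H(\lambda)=b\operatorname{Tr}H,\qquad b:=\frac{\|g\|^2}n. \tag{2.4}
$$
Note that $b\in[0.9,1.1]$ with probability at least $1-2e^{-cn}$.

### 2.3 Main Result

**Theorem 2.1.** *For every $r\ge1$ there are constants $C_r,c_r>0$, independent of $G$, such that for $m\ge C_rn$ the following statements hold with probability at least $1-C_r/n$.*

1. *All $H\in\mathcal H_r$ satisfy*
$$
c_r\|H\|_*\le\frac1m\|\mathcal A(H)\|_{\ell_1}\le2\|H\|_* . \tag{2.5}
$$
2. *For all $X^0\succeq0$ of rank at most $r$ and all $e\in\mathbb R^m$, every minimizer $\hat X$ of (1.1) with $y=\mathcal A(X^0)+e$ satisfies*
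$$
\|\hat X-X^0\|_*\le\frac{C_r}m\ \min_{|J|\le c_rm}\|e_{J^c}\|_{\ell_1}. \tag{2.6}
$$

In particular, recovery is exact if at most $c_rm$ samples are corrupted. The case $r=1$ also yields stability in the usual bi-Lipschitz sense. Let $\operatorname{dist}(x,x')=\min_{|\zeta|=1}\|x-\zeta x'\|$.

**Corollary 2.2.** *On the event of Theorem 2.1 with $r=1$, all $x,x'\in\mathbb C^n$ satisfy*
$$
c\operatorname{dist}(x,x')^2\le\frac1m\sum_{j=1}^m\big(|g_{\lambda_j}^*x|-|g_{\lambda_j}^*x'|\big)^2\le2\operatorname{dist}(x,x')^2 .
$$

For fixed $r$ the sampling rate is optimal, since fewer than $n$ vectors do not span $\mathbb C^n$. By the upper bound in (2.5), noise of $\ell_1$-norm $2m\|xx^*-x'x'^*\|_*$ can turn the data of $x$ into those of $x'$. Hence no method improves on the error in Theorem 1.1 by more than a constant. Some assumption on the window is also needed: if its entries have constant modulus, all standard basis vectors have the same spectrogram.

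## 3 Preliminaries

### 3.1 Concentration Inequalities

We use Gaussian concentration, the bounded differences inequality, symmetrization and the contraction principle in their standard forms; see [BLM13]. We also need two results on random matrices.

**Theorem 3.1.** *Let $X=\sum_jZ_j$, where the $Z_j\in\mathbb C^{n\times n}$ are independent and centered with $\|Z_j\|\le R$. Set*
$$
\sigma^2=\max\{\|\mathbb EXX^*\|,\|\mathbb EX^*X\|\},\qquad v^2=\sup_{\|A\|_F=1}\mathbb E|\operatorname{Tr}(A^*X)|^2 .
$$
*Then*
$$
(\mathbb E\|X\|^2)^{1/2}\lesssim\sigma\sqrt{\log n}+R\log n, \tag{3.1}
$$
$$
\mathbb E\|X\|\lesssim\sigma+v\log^{3/2}n+R\log^2n. \tag{3.2}
$$

For (3.1) see [Tro16]. Inequality (3.2) follows by Young's inequality from the bound
$$
\mathbb E\|X\|\le2\sigma+C\big(v^{1/2}\sigma^{1/2}\log^{3/4}n+R^{1/3}\sigma^{2/3}\log^{2/3}n+R\log n\big)
$$
of Brailovskaya and van Handel [BvH24], which builds on [BBvH23].

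**Theorem 3.2** ([Tik18], case $p=4$). *Let $\zeta\in\mathbb R^d$ be centered with identity covariance, and suppose $\mathbb E\langle\zeta,x\rangle^4\le B$ for all unit vectors $x$. If $\zeta_1,\dots,\zeta_m$ are independent copies and $m\ge2d$, then with probability at least $1-1/d$*
$$
\Big\|\frac1m\sum_{j=1}^m\zeta_j\zeta_j^T-\mathrm{Id}\Big\|\lesssim_B\frac{\max_j\|\zeta_j\|^2}m+\sqrt{\frac dm}\,\log^4\frac md .
$$

### 3.2 Suprema of Chaos Processes

For a set $\mathcal X$ of matrices, let $d_F(\mathcal X)$ and $d_{2\to2}(\mathcal X)$ be the suprema of the Frobenius and operator norms over $\mathcal X$. Let $N(\mathcal X,u)$ be the smallest number of operator norm balls of radius $u$, centered in $\mathcal X$, that cover $\mathcal X$. Talagrand's functional for the operator norm obeys Dudley's inequality
$$
\gamma_2(\mathcal X)\lesssim\int_0^{2d_{2\to2}(\mathcal X)}\sqrt{\log N(\mathcal X,u)}\,du. \tag{3.3}
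$$
We use the upper half of the chaos bound of Krahmer, Mendelson and Rauhut.

**Theorem 3.3** ([KMR14]). *Let $\mathcal X=-\mathcal X\subset\mathbb C^{n\times n}$ and $t>0$. With probability at least $1-2e^{-t}$,*
$$
\sup_{M\in\mathcal X}\|Mg\|\lesssim d_F(\mathcal X)+\gamma_2(\mathcal X)+\sqrt t\,d_{2\to2}(\mathcal X).
$$

## 4 Outline of the Proof

The main task is to prove $\|f_H\|_{L_1}\gtrsim_r\|H\|_*$ on $\mathcal H_r$, which is a statement about the full Gabor system. The difficulty is that the window has only $n$ random entries, no more than the signal has unknowns. Concentration for a fixed $H$ is therefore too weak for a direct union bound. Nor can we compare second and fourth moments of $f_H$, as is done for 4-designs in [KRT17]. For $H=gg^*/n$, the value $f_H(0)$ alone makes the fourth moment of order $n^2$.

We use three facts instead. Let
$$
B_\delta=\{\mu\in\Gamma:|\alpha(\mu)|\le\delta\}.
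$$

1. If $f_H$ is small in $L_1$, then it is close in $L_2$ to a function with boundedly many nonzero values. This is the chaos estimate (Section 5.2).
2. For $\|H\|_*\le1$, the coefficients $w_H$ have little energy on $B_\delta$ when $\delta$ is a small constant. Here a union bound works, because the accuracy of the net does not depend on $\delta$ (Section 5.3).
3. A function with boundedly many nonzero values has a fraction $\gtrsim\delta^2$ of its Fourier energy on $B_\delta$ (Section 5.3).

By (2.3) and the second fact, the energy of $\widehat{f_H}$ on $B_\delta$ is much smaller than $\delta^2$. By the third fact $f_H$ is then not nearly sparse, and by the first it is not small in $L_1$ (Section 5.4). In Section 5.5 we pass to $O(n)$ samples by Mendelson's small ball method [Men15].

## 5 Proof of the Main Theorem

### 5.1 Sufficient Conditions for Recovery

The following null space argument is standard; compare [Han17].

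**Lemma 5.1.** *Let $J\subset\{1,\dots,m\}$ and $\beta>0$. Suppose that*
$$
\|\mathcal A(H)\|_{\ell_1}-2\|\mathcal A(H)_J\|_{\ell_1}\ge\beta m\|H\|_*\quad\text{for all }H\in\mathcal H_r. \tag{5.1}
$$
*Then, in the setting of Theorem 2.1(2), $\|\hat X-X^0\|_*\le2\|e_{J^c}\|_{\ell_1}/(\beta m)$.*

*Proof.* The quadratic form of $H=\hat X-X^0$ is nonnegative on $\ker X^0$, so $H\in\mathcal H_r$. Minimality and the triangle inequality give
$$
\|e\|_{\ell_1}\ge\|\mathcal A(H)-e\|_{\ell_1}\ge\|e_J\|_{\ell_1}-\|\mathcal A(H)_J\|_{\ell_1}+\|\mathcal A(H)_{J^c}\|_{\ell_1}-\|e_{J^c}\|_{\ell_1}.
$$
Thus the left side of (5.1) is at most $2\|e_{J^c}\|_{\ell_1}$. ∎

### 5.2 Large Gabor Coefficients

**Proposition 5.2.** *With probability $1-O(n^{-2})$, for all unit vectors $x$ and all $1\le s\le n^2$, the $s$-th largest of the numbers $|x^*g_\lambda|$, $\lambda\in\Gamma$, is at most*
$$
C\Big(\sqrt{n/s}+\log^2(4n^2/s)\Big).
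$$

A bound with $\log^2n$ as the second term follows from the restricted isometry property of Gabor matrices [KMR14]; compare the order statistics in [PS19]. For our purpose the second term must stay bounded when $s$ is proportional to $n^2$.

Let $\Omega=\{\epsilon\,\pi(\lambda):\lambda\in\Gamma,\ \epsilon\in\{\pm1,\pm i\}\}$, a set of $4n^2$ unitary matrices. For fixed $s$ define
$$
\mathcal X_s=\Big\{M_E=\frac1s\sum_{U\in E}U\ :\ E\subset\Omega,\ |E|=s\Big\},
$$
$$
\rho=\frac s{4n^2},\qquad \ell=\log\frac1\rho>1,\qquad \Delta=\min\{1,(\rho n)^{-1/2}\}.
$$
The set $\mathcal X_s$ is symmetric. By (2.1) and the triangle inequality,
$$
d_F(\mathcal X_s)\le2\sqrt{n/s}=(\rho n)^{-1/2},\qquad d_{2\to2}(\mathcal X_s)\le\Delta .
$$
Moreover,
$$
\Delta^2\log n\lesssim\ell. \tag{5.2}
$$
Indeed, $\ell\ge\frac12\log n$ if $\rho\le n^{-1/2}$, and $\Delta^2\le n^{-1/2}$ otherwise.

The next lemma refines Maurey's empirical method [Car85]. Each sampled matrix costs entropy $\ell$ rather than $\log n$.

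**Lemma 5.3.** *For $0<u\le\Delta$ we have $\log N(\mathcal X_s,u)\lesssim\ell^2/u^2$.*

*Proof.* Let $k=\lceil C_1\ell/u^2\rceil$, with $C_1\ge1$ to be chosen. Fix $E$, draw $U_1,\dots,U_k$ independently and uniformly from $E$, and set $X=\sum_j(U_j-M_E)$. In Theorem 3.1 we have $\sigma^2\le k$ and may take $R=2$. By (2.1),
$$
v^2\le\frac ks\sup_{\|A\|_F=1}\sum_{U\in\Omega}|\operatorname{Tr}(A^*U)|^2=\frac k{\rho n}.
$$
If $\rho\le n^{-1/2}$, then $\log n\le2\ell\le2k$, and (3.1) gives $\mathbb E\|X\|\lesssim\sqrt{k\ell}$. If $\rho>n^{-1/2}$, then $k\ge\Delta^{-2}\ge\sqrt n$ and $v^2\le k/\sqrt n$, so (3.2) gives $\mathbb E\|X\|\lesssim\sqrt k$. In both cases, for $C_1$ large enough, Markov's inequality shows that
$$
\Big\|\frac1k\sum_{j=1}^kU_j-M_E\Big\|\le\frac u4 \tag{5.3}
$$
with probability at least $1/2$.

Consequently, a uniformly random tuple from $\Omega^k$ satisfies (5.3) with probability at least $\rho^k/2$. Draw $N=\lceil8n^2\rho^{-k}\rceil$ such tuples independently. The probability that none satisfies (5.3) for a given $E$ is at most $e^{-4n^2}$. There are at most $2^{4n^2}$ sets $E$, so some list of $N$ tuples serves all of them.

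After moving the centers into $\mathcal X_s$ we obtain
$$
\log N(\mathcal X_s,u)\le k\ell+\log(9n^2)\lesssim\ell^2/u^2,
$$
where the last step uses (5.2) and $u\le\Delta$. ∎

*Proof of Proposition 5.2.* Fix $s$ and set $u_0=n^{-1/2}\le\Delta$. By Lemma 5.3 there is a symmetric $u_0$-net $\mathcal N\subset\mathcal X_s$ with $\log|\mathcal N|\lesssim\ell^2n$. Since $N(\mathcal N,u)\le N(\mathcal X_s,u/2)$ and $\Delta/u_0\le\rho^{-1/2}$, inequality (3.3) yields
$$
\gamma_2(\mathcal N)\lesssim u_0\ell\sqrt n+\int_{u_0}^{2\Delta}\frac\ell u\,du\lesssim\ell^2 .
$$
Apply Theorem 3.3 to $\mathcal N$ with $t=4\log n$, use (5.2), and take a union bound over $s$. On the event $\|g\|\le2\sqrt n$, passing from $\mathcal N$ to $\mathcal X_s$ costs at most $u_0\|g\|\le2$. Hence, with probability $1-O(n^{-2})$,
$$
\sup_{M\in\mathcal X_s}\|Mg\|\lesssim\sqrt{n/s}+\ell^2\quad\text{for all }s.
$$
Given $x$, take the $s$ points $\lambda$ with the largest values $|x^*g_\lambda|$. For each of them choose $\epsilon_\lambda\in\{\pm1,\pm i\}$ with $\operatorname{Re}(\epsilon_\lambda x^*g_\lambda)\ge|x^*g_\lambda|/\sqrt2$. For $E=\{\epsilon_\lambda\pi(\lambda)\}$, the $s$-th largest value is then at most $\sqrt2\operatorname{Re}(x^*M_Eg)\le\sqrt2\|M_Eg\|$. ∎

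**Corollary 5.4.** *There is an absolute constant $C_0$ such that on the event of Proposition 5.2 the following holds for all Hermitian $H$ with $\|H\|_*\le1$. First, $\|f_H\|_{L_2}^2\le C_0$. Second, for every integer $K\ge1$ one can write $f_H=p+q$, where $p$ has at most $K$ nonzero values and*
$$
\|q\|_{L_2}^2\le C_0\big(K^{-1/2}+K\|f_H\|_{L_1}\big). \tag{5.4}
$$

*Proof.* Let $f_{(s)}$ be the $s$-th largest value of $|f_H|$. By the spectral decomposition of $H$, every $D\subset\Gamma$ of size $s$ satisfies
$$
\sum_{\lambda\in D}|f_H(\lambda)|\le\sup_{\|x\|=1}\sum_{\lambda\in D}|x^*g_\lambda|^2\lesssim\sum_{j=1}^s\Big(\frac nj+\Big(\frac{n^2}j\Big)^{1/4}\Big).
$$
Since $\log(es)\lesssim s^{1/4}$, it follows that
$$
f_{(s)}\lesssim ns^{-3/4}+(n^2/s)^{1/4}.
$$
Summing the squares proves the first claim.

Let $p$ retain the $K$ values of $f_H$ of largest modulus. The range $K<s\le n^2/K$ contributes $O(K^{-1/2})$ to $\|q\|_{L_2}^2$. For $s>n^2/K$ we have $f_{(s)}\lesssim K$, so this range contributes $O(K\|f_H\|_{L_1})$. ∎

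### 5.3 Small Values of the Ambiguity Function

We first show that proportionally many quadratic forms are very unlikely to be small together. The exponent $L$ below is arbitrary, which will allow us to beat a net of any exponential size.

**Lemma 5.5.** *For all $\vartheta\in(0,1]$ and $L\ge1$ there is $\delta\in(0,1]$ with the following property. Let $\vartheta n\le s\le n$, and let $P_1,\dots,P_s$ be Hermitian $n\times n$ matrices with*
$$
\|P_j\|\le1,\qquad\operatorname{Tr}P_j^2\ge n/2,\qquad\operatorname{Tr}(P_jP_k)=0\quad(j\ne k).
$$
*Then $\mathbb P\big(\max_j|g^*P_jg|\le\delta\sqrt n\big)\le e^{-Ln}$.*

*Proof.* **Step 1: Reduction to a determinant.** We begin with the Fourier method of Esseen and Halász. Let $z\sim\mathcal N(0,\mathrm{Id}_s)$ and $\xi\sim\mathcal{CN}(0,\mathrm{Id}_n)$ be independent of each other and of $g$. Set
$$
M_z=\sum_jz_jP_j,\qquad A_z=\frac{M_z}{\delta\sqrt n},\qquad Q_j=\frac{g^*P_jg}{\delta\sqrt n}.
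$$
For Hermitian $A$ we have $\mathbb Ee^{ig^*Ag}=\det(\mathrm{Id}-iA)^{-1}$. Therefore
$$
\begin{aligned}
\mathbb P\big(\max_j|Q_j|\le1\big)&\le e^{s/2}\,\mathbb Ee^{-\|Q\|^2/2}=e^{s/2}\,\mathbb Ee^{ig^*A_zg}\\
&\le e^{s/2}\,\mathbb E\det(\mathrm{Id}+A_z^2)^{-1/2}\le e^{n/2}Z^{1/2},
\end{aligned}
$$
where
$$
Z=\mathbb E\det(\mathrm{Id}+A_z^2)^{-1}=\mathbb Ee^{-\|A_z\xi\|^2}.
$$
It suffices to show that $\log(1/Z)\ge(2L+1)n$.

**Step 2: A change of measure.** Let $\tilde{\mathbb P}$ have density $Z^{-1}e^{-\|A_z\xi\|^2}$ with respect to the law of $(z,\xi)$. For fixed $\xi$, the quantity $\|A_z\xi\|^2$ is a nonnegative quadratic form in $z$. Under $\tilde{\mathbb P}$, the conditional law of $z$ given $\xi$ is therefore $\mathcal N(0,S_\xi)$ with $0\prec S_\xi\preceq\mathrm{Id}$.

The marginals of $\xi$ and $z$ have densities $Z^{-1}(\det S_\xi)^{1/2}$ and $Z^{-1}\det(\mathrm{Id}+A_z^2)^{-1}$ with respect to their original laws. Nonnegativity of relative entropy gives
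$$
\log\frac1Z\ge-\frac12\,\tilde{\mathbb E}\log\det S_\xi,\qquad
\log\frac1Z\ge\tilde{\mathbb E}\log\det(\mathrm{Id}+A_z^2). \tag{5.5}
$$
Put $t=\tilde{\mathbb E}\operatorname{Tr}S_\xi/s=\tilde{\mathbb E}\|z\|^2/s\in(0,1]$. By concavity of the logarithm, the first inequality implies
$$
\log\frac1Z\ge\frac{\vartheta n}2\log\frac1t. \tag{5.6}
$$

**Step 3: The spectrum of $M_z$.** Under $\tilde{\mathbb P}$, let $Y$ be the square of a uniformly chosen eigenvalue of $M_z$. Orthogonality of the $P_j$ gives $\tilde{\mathbb E}Y\ge ts/2$.

Conditionally on $\xi$, we can write $M_z=\sum_i\gamma_iD_i$ with independent standard Gaussians $\gamma_i$ and Hermitian $D_i$. Since $S_\xi\preceq\mathrm{Id}$, the matrix $V=\sum_iD_i^2=\tilde{\mathbb E}[M_z^2\mid\xi]$ satisfies $V\preceq\sum_jP_j^2\preceq s\,\mathrm{Id}$. Wick's formula and the inequality $\operatorname{Tr}(D_iD_kD_iD_k)\le\operatorname{Tr}(D_i^2D_k^2)$ yield
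$$
\tilde{\mathbb E}[\operatorname{Tr}M_z^4\mid\xi]\le3\operatorname{Tr}V^2\le3s\operatorname{Tr}V .
$$
Thus $\tilde{\mathbb E}Y^2\le3s\,\tilde{\mathbb E}Y$. By the Paley–Zygmund inequality,
$$
\tilde{\mathbb P}(Y\ge ts/4)\ge\frac{(\tilde{\mathbb E}Y)^2}{4\,\tilde{\mathbb E}Y^2}\ge\frac t{24}.
$$
The second inequality in (5.5) now implies
$$
\log\frac1Z\ge\frac{tn}{24}\log\Big(1+\frac{t\vartheta}{4\delta^2}\Big). \tag{5.7}
$$
Let $t_0=e^{-2(2L+1)/\vartheta}$. If $t\le t_0$, then (5.6) gives the claim. If $t>t_0$, then (5.7) gives it, provided $\delta$ is small enough in terms of $\vartheta$ and $L$. ∎

We can now prove the uncertainty principle.

**Proposition 5.6.** *For every $\eta\in(0,1]$ there is $\delta\in(0,1]$ such that for $n\ge C_\eta$, with probability at least $1-e^{-n}$,*
$$
\|w_H\mathbf 1_{B_\delta}\|\le\eta\|H\|_*\quad\text{for all }H\in\mathbb C^{n\times n}.
$$

*Proof.* The left side is a seminorm in $H$ and is at most $\|H\|_F$. By the singular value decomposition it suffices to treat $H=uv^*$ with unit vectors $u,v$. It further suffices to prove the bound $\eta/2$ for $u,v$ in an $\eta/4$-net of the sphere. Such a net can be chosen to give at most $(9/\eta)^{4n}$ pairs.

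Fix one pair. By (2.2), $\omega(\mu)=|w_{uv^*}(\mu)|^2$ is a probability measure on $\Gamma$ whose atoms have mass at most $1/n$. Set $\beta=\eta^2/4$ and $s=\lfloor\beta n/4\rfloor$, so that $s\ge\beta n/8$ for large $n$. Draw $\mu_1,\dots,\mu_s$ i.i.d. from $\omega$, independently of $g$. Let $\mathcal E$ be the event that all $\mu_j$ lie in $B_\delta$ and $\mu_j\ne\pm\mu_k$ for $j\ne k$.

If $\omega(B_\delta)\ge\beta$, each successive draw meets these requirements with conditional probability at least $\beta-2s/n\ge\beta/2$. Hence
$$
\mathbb P(\mathcal E)\ge(\beta/2)^s\,\mathbb P\big(\omega(B_\delta)\ge\beta\big).
$$

For an upper bound, condition on points with $\mu_j\ne\pm\mu_k$ for $j\ne k$. The squared Frobenius norms of the Hermitian matrices
$$
\tfrac12\big(\pi(\mu_j)+\pi(\mu_j)^*\big)\quad\text{and}\quad\tfrac1{2i}\big(\pi(\mu_j)-\pi(\mu_j)^*\big)
$$
add up to $n$. Let $P_j$ be one with the larger norm. It lies in the span of $\pi(\mu_j)$ and $\pi(-\mu_j)$, so by (2.1) the $P_j$ satisfy the hypotheses of Lemma 5.5. Moreover $|g^*P_jg|\le\sqrt n\,|\alpha(\mu_j)|$. For any $L$, the lemma with $\vartheta=\beta/8$ therefore provides $\delta$ such that $\mathbb P(\mathcal E)\le e^{-Ln}$.

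The total failure probability is at most $(9/\eta)^{4n}(2/\beta)^ne^{-Ln}$. This is at most $e^{-n}$ for a suitable $L=L(\eta)$. ∎

Sparse functions on $\Gamma$ behave in the opposite way.

**Proposition 5.7.** *Let $\delta\in(0,1]$ and $K\ge1$. For $n\ge C_{\delta,K}$, with probability at least $1-n^{-2}$, every $p:\Gamma\to\mathbb C$ with at most $K$ nonzero values satisfies*
$$
\|\hat p\,\mathbf 1_{B_\delta}\|\ge\frac\delta5\|p\|_{L_2}.
$$

*Proof.* Let $\varphi(z)=(1-|z|/\delta)_+$ and $\varphi_\mu=\varphi(\alpha(\mu))$. Then $0\le\varphi_\mu\le\mathbf 1_{B_\delta}(\mu)$.

**Step 1: The means.** For $\mu\ne0$, the eigenvalues $\zeta_l$ of $\pi(\mu)$ are unimodular and sum to zero. By unitary invariance, $\alpha(\mu)$ is distributed as $n^{-1/2}\sum_l\zeta_l(|g(l)|^2-1)$. Let $W_\mu$ be the centered Gaussian vector in $\mathbb C\cong\mathbb R^2$ with the same covariance. This covariance has trace one, so comparison with a standard Gaussian vector gives
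$$
\mathbb E\varphi(W_\mu)\ge\tfrac12\,\mathbb P(|W_\mu|\le\delta/2)\ge\tfrac12\big(1-e^{-\delta^2/8}\big)\ge\delta^2/18 .
$$
The variables $\zeta_l(|g(l)|^2-1)$ have uniformly bounded third moments. Approximate $\varphi$ uniformly by smooth compactly supported functions and apply Lindeberg's replacement argument. This shows that $\mathbb E\varphi_\mu-\mathbb E\varphi(W_\mu)\to0$ as $n\to\infty$, uniformly in $G$ and $\mu\neq0$. Hence $\mathbb E\varphi_\mu\ge\delta^2/20$ for all $\mu\ne0$ once $n\ge C_\delta$.

**Step 2: The fluctuations.** For $\nu\in\Gamma$ set
$$
D(\nu)=n^{-2}\sum_\mu(\varphi_\mu-\mathbb E\varphi_\mu)[\nu,\mu].
$$
By (2.2), the ambiguity functions of two windows $g,g'$ have Euclidean distance
$$
\|gg^*-g'g'^*\|_F\le(\|g\|+\|g'\|)\,\|g-g'\|.
$$
By Cauchy–Schwarz, $D(\nu)$ is thus a $4/(\delta\sqrt n)$-Lipschitz function of $g$ on the ball of radius $2\sqrt n$. It is also centered and bounded by one. Composing it with the projection onto that ball changes it only on an event of probability $O(e^{-cn})$. Gaussian concentration and a union bound give $\max_\nu|D(\nu)|\le n^{-1/4}$ with probability at least $1-n^{-2}$, for $n\ge C_\delta$.

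**Step 3: Conclusion.** On this event, every $p$ as in the statement satisfies
$$
\Big|\sum_\mu(\varphi_\mu-\mathbb E\varphi_\mu)|\hat p(\mu)|^2\Big|
=\frac1{n^2}\Big|\sum_{\lambda,\lambda'}p(\lambda)\overline{p(\lambda')}D(\lambda'-\lambda)\Big|
\le Kn^{-1/4}\|p\|_{L_2}^2 .
$$
Also $|\hat p(0)|^2\le Kn^{-2}\|p\|_{L_2}^2$. For $n\ge C_{\delta,K}$ we conclude that
$$
\|\hat p\,\mathbf 1_{B_\delta}\|^2\ge\Big(\frac{\delta^2}{20}\big(1-Kn^{-2}\big)-Kn^{-1/4}\Big)\|p\|_{L_2}^2\ge\frac{\delta^2}{25}\|p\|_{L_2}^2 .\qquad∎
$$

### 5.4 A Lower Bound for the Full Gabor System

**Theorem 5.8.** *For every $r\ge1$ there is $c_0=c_0(r)\in(0,1)$ such that for $n\ge C_r$, with probability $1-O(n^{-2})$,*
$$
\|f_H\|_{L_1}\ge c_0\|H\|_*\quad\text{for all }H\in\mathcal H_r .
$$

*Proof.* Set $\kappa=1/(4\sqrt r)$. We choose the following constants in order, all depending only on $r$.

- Let $\delta_0$ be given by Proposition 5.6 for $\eta=\kappa/2$, and set $a=\delta_0\kappa/2$.
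- Let $\delta$ be given by Proposition 5.6 for $\eta=a/10$.
- Let $K$ be an integer with $C_0K^{-1/2}\le\frac12(a\delta/12)^2$.

We work on the event that $b\ge0.9$ and that Corollary 5.4, both instances of Proposition 5.6, and Proposition 5.7 for $(\delta,K)$ hold.

Let $H\in\mathcal H_r$ with $\|H\|_*=1$, and let $H_-\succeq0$ be its negative part. If $\operatorname{Tr}H_-\le1/4$, then $\operatorname{Tr}H\ge1/2$, and (2.4) gives $\|f_H\|_{L_1}\ge0.45$.

Otherwise $\|H\|_F\ge\kappa$, because $H_-$ has rank at most $r$. By (2.2), (2.3) and the choice of $\delta_0$,
$$
\|f_H\|_{L_2}\ge\delta_0\|w_H\mathbf 1_{\Gamma\setminus B_{\delta_0}}\|\ge\delta_0(\kappa-\kappa/2)=a .
$$
By the choice of $\delta$,
$$
\|\widehat{f_H}\mathbf 1_{B_\delta}\|\le\delta\|w_H\mathbf 1_{B_\delta}\|\le\delta a/10.
$$
Decompose $f_H=p+q$ as in Corollary 5.4. Proposition 5.7 gives
$$
\frac\delta5\|p\|_{L_2}\le\|\hat p\,\mathbf 1_{B_\delta}\|\le\frac{\delta a}{10}+\|q\|_{L_2}.
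$$
It follows that
$$
a\le\|p\|_{L_2}+\|q\|_{L_2}\le\frac a2+\frac6\delta\|q\|_{L_2},
$$
so $\|q\|_{L_2}\ge a\delta/12$. Now (5.4) and the choice of $K$ yield $\|f_H\|_{L_1}\ge(a\delta/12)^2/(2C_0K)$. ∎

### 5.5 Subsampling

In this subsection the window is fixed and only the points $\lambda_j$ are random. Write
$$
S=\frac1m\sum_{j=1}^mg_{\lambda_j}g_{\lambda_j}^*-b\,\mathrm{Id},
$$
which is centered by (2.4).

**Lemma 5.9.** *Suppose that $b\in[0.9,1.1]$ and that $\|f_H\|_{L_2}^2\le C_0$ for all Hermitian $H$ with $\|H\|_*\le1$. Let $\varepsilon\in(0,1)$ and $T=2C_0/\varepsilon$. If $n\ge C_\varepsilon$ and $m\ge C_\varepsilon n$, then with probability at least $1-1/n$ we have $\|S\|\le\varepsilon$ and, for all such $H$,*
$$
\frac1m\sum_{j=1}^m\min\{|f_H(\lambda_j)|,T\}\ge\|f_H\|_{L_1}-\varepsilon. \tag{5.8}
$$

*Proof.* Let $\theta_j$ be independent uniform phases. Regard $\zeta_j=\sqrt{2/b}\,e^{i\theta_j}g_{\lambda_j}$ as a vector in $\mathbb R^{2n}$. It is centered, has identity covariance by (2.4), and has squared norm $2n$. Its one-dimensional marginals have bounded fourth moments, by the hypothesis applied to $H=xx^*$. In terms of the real inner product,
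$$
|x^*g_{\lambda_j}|^2=\tfrac b2\big(\langle\zeta_j,x\rangle^2+\langle\zeta_j,ix\rangle^2\big).
$$
Theorem 3.2 therefore gives $\|S\|\lesssim(n/m)^{1/4}$ with probability at least $1-1/(2n)$. This proves the bound on $\|S\|$.

By (3.1) we also have $(\mathbb E\|S\|^2)^{1/2}\lesssim\log n$. Applying Cauchy–Schwarz on the exceptional event, we obtain
$$
\mathbb E\|S\|\lesssim(n/m)^{1/4}+n^{-1/2}\log n .
$$

Let $\psi(t)=\min\{|t|,T\}$ and
$$
W=\sup_{H=H^*,\ \|H\|_*\le1}\Big|\frac1m\sum_j\psi(f_H(\lambda_j))-\|\psi\circ f_H\|_{L_1}\Big|.
$$
With independent random signs $\epsilon_j$, symmetrization, contraction and desymmetrization give
$$
\mathbb EW\le\frac4m\,\mathbb E\Big\|\sum_j\epsilon_jg_{\lambda_j}g_{\lambda_j}^*\Big\|\le8\,\mathbb E\|S\|+\frac{4b}{\sqrt m}\le\frac\varepsilon4,
$$
if $C_\varepsilon$ is large enough. By the bounded differences inequality, $W\le\varepsilon/2$ except with probability $\exp(-\varepsilon^2m/(8T^2))\le1/(2n)$. Finally,
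$$
\|f_H\|_{L_1}-\|\psi\circ f_H\|_{L_1}\le\|f_H\|_{L_2}^2/T\le\varepsilon/2,
$$
which proves (5.8). ∎

### 5.6 Proof of Theorem 2.1

We may assume that $n$ is large in terms of $r$, since otherwise the probability bound is trivial after enlarging $C_r$. With probability $1-O(n^{-2})$, the window satisfies the conclusion of Theorem 5.8 and, by Corollary 5.4, the hypotheses of Lemma 5.9. Condition on such a window and apply the lemma with $\varepsilon=c_0/14$.

By Theorem 5.8 and (5.8), all $H\in\mathcal H_r$ satisfy
$$
\frac1m\|\mathcal A(H)\|_{\ell_1}\ge(c_0-\varepsilon)\|H\|_* .
$$
For a unit vector $x$ we have $\frac1m\sum_j|x^*g_{\lambda_j}|^2\le b+\varepsilon\le2$. By the spectral decomposition, this gives the upper bound in (2.5).

Next apply (5.8) to $H=xx^*$, for which $\|f_H\|_{L_1}=b$. Subtracting it from the bound $b+\varepsilon$ yields
$$
\frac1m\sum_j\big(|x^*g_{\lambda_j}|^2-T\big)_+\le2\varepsilon .
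$$
If $|J|\le\varepsilon m/T$, it follows that $\sum_{j\in J}|x^*g_{\lambda_j}|^2\le3\varepsilon m$. Hence $\|\mathcal A(H)_J\|_{\ell_1}\le3\varepsilon m\|H\|_*$ for all Hermitian $H$. Thus (5.1) holds for all these $J$ with $\beta=c_0-7\varepsilon=c_0/2$, and Lemma 5.1 gives (2.6). ∎

*Proof of Corollary 2.2.* Multiply $x'$ by a phase so that $x^*x'\ge0$. Set $u=x-x'$ and $v=x+x'$. Then $\|u\|=\operatorname{dist}(x,x')$, $\|v\|^2\ge\|x\|^2+\|x'\|^2$, and $u^*v$ is real. The upper bound follows from the triangle inequality and (2.5) for $uu^*$.

For the lower bound, the matrix $H=xx^*-x'x'^*=\frac12(uv^*+vu^*)$ lies in $\mathcal H_1$ and satisfies $\|H\|_F\ge\|u\|\|v\|/\sqrt2$. Denote the middle term of the corollary by $D^2$. By (2.5) and Cauchy–Schwarz,
$$
\|u\|\|v\|\lesssim\frac1m\|\mathcal A(H)\|_{\ell_1}\le2D\big(\|x\|^2+\|x'\|^2\big)^{1/2}\le2D\|v\| .
$$
This proves the claim, since $v=0$ only if $x=x'=0$. ∎

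## 6 Outlook

Our constants are independent of the dimension, but the two successive applications of Proposition 5.6 make them far too large to predict practical sampling rates. For the same reason, $C_r$ grows rapidly with $r$, whereas counting degrees of freedom suggests that $m\gtrsim rn$ should suffice.

The proof also uses that the sampling points are independent. In ptychography one usually records all frequencies at a few window positions, so the sampling set has the form $G_0\times\widehat G$ with $G_0\subset G$. Theorem 5.8 covers $G_0=G$. Our argument does not decide whether polylogarithmically many positions suffice.
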